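# The angular valuations of a Riemannian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smooth valuation on a Riemannian manifold is *angular* if multiplication by it preserves angular curvature measures. Wannerer proved that the Lipschitz–Killing valuations are angular. Bernig, Fu and Solanes conjectured that there are no others. We determine all angular valuations on every Riemannian $n$-manifold. Besides the Lipschitz–Killing valuations and elementary examples in the two top degrees, there is one infinite-dimensional family in each degree $n-q$ with $2\le q\le n/2$. It is parametrized by arbitrary fields of trace-free curvature tensors of order $q$. Thus the conjecture holds in all degrees below $n/2$ and fails in every other degree.

## 1. Introduction

Let $M$ be a connected Riemannian manifold of dimension $n\ge2$. Let $\mathcal V(M)$ be Alesker's algebra of smooth valuations, with its filtration $\mathcal V_0\supset\dots\supset\mathcal V_n$. The last term $\mathcal V_n$ consists of the smooth measures. The space $\mathcal C(M)$ of smooth curvature measures is a module over $\mathcal V(M)$, and taking total mass defines a module map $\operatorname{glob}\colon\mathcal C(M)\to\mathcal V(M)$. The intrinsic volumes $V_0=\chi,V_1,\dots,V_n$ span the Lipschitz–Killing algebra $\mathcal{LK}(M)$, and $V_k$ is a nonzero multiple of $V_1^k$.

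The Levi-Civita connection identifies each $\Psi\in\mathcal C(M)$ with a smooth field $p\mapsto\Psi_p$ of translation-invariant curvature measures on the tangent spaces [BFS1]. One calls $\Psi$ *angular* if for every $p$ there are *weights* $f_k\colon\operatorname{Gr}_k(T_pM)\to\mathbb R$ such that
$$
\Psi_p(P,U)=\sum_{k=0}^n\ \sum_{\dim F=k}f_k(\overline F)\,\gamma(F,P)\operatorname{vol}_k(F\cap U)
$$
for all polytopes $P$ and Borel sets $U$ in $T_pM$. Here $F$ runs over the faces of $P$, $\overline F$ is the linear subspace parallel to $F$, and $\gamma(F,P)$ is the external angle. This is the definition in [W1]; Section 7 treats a variant. Write $\mathcal A(M)$ for the space of angular curvature measures. The algebra of *angular valuations* is
$$
\mathfrak a(M)=\{\mu\in\mathcal V(M):\mu\cdot\mathcal A(M)\subset\mathcal A(M)\}.
$$

### Previous results

Bernig, Fu and Solanes conjectured that $\mathfrak a(M)=\mathcal{LK}(M)$; see [BFS1, Conjecture 3] and [W1, Conjecture 1.1]. Special cases of the statement $\mathcal{LK}(M)\cdot\mathcal A(M)\subset\mathcal A(M)$ were obtained in [BFS1] and [FW]. The main theorem of [W1] is the general inclusion
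$$
\mathcal{LK}(M)\subset\mathfrak a(M).
$$
That paper also classifies the translation-invariant angular curvature measures, and [W2] extends this classification to continuous valuations.

On the reverse inclusion, the only result we know of is in [BFS2]. It describes the *invariant* valuations on complex space forms that preserve the *invariant* angular curvature measures. It also observes that on $\mathbb C^4$ these include a valuation of degree $4$ that is not Lipschitz–Killing. To our knowledge, $\mathfrak a(M)$ has not been determined even for $M=\mathbb R^n$.

### New results

For a $q$-dimensional subspace $N$ of a Euclidean space $E$, let $\vec N\in\Lambda^qE$ be a unit $q$-vector spanning it. Let $\mathcal B_q(E)\subset\Lambda^qE\otimes\Lambda^qE$ be the span of the tensors $\vec N\otimes\vec N$. We view its elements as bilinear forms and write $B(N)=B(\vec N,\vec N)$. Let $\mathcal W_q(E)\subset\mathcal B_q(E)$ be the subspace of trace-free tensors. It is nonzero exactly when $2q\le\dim E$. For $q=2$, these are the spaces of algebraic curvature tensors and of Weyl tensors.

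A smooth section $B$ of $\mathcal B_q(TM)$ defines an angular curvature measure $\Phi_B$ of degree $n-q$, whose weight at $p$ is $L\mapsto B_p(L^\perp)$. Put $\mu_B=\operatorname{glob}\Phi_B$.

**Theorem A.** *For $\mu\in\mathcal V(M)$ the following are equivalent.*

**(a)** *$\mu$ is angular.*

**(b)** *$\mu\cdot\Gamma$ is angular for at least one $\Gamma\in\mathcal A(M)$ whose component of degree $0$ vanishes nowhere.*

**(c)** *There are constants $c_k$, smooth sections $W_q$ of $\mathcal W_q(TM)$, and an angular curvature measure $\Xi$ with components only in degrees $n-1$ and $n$, such that*
$$
\mu=\sum_{k=0}^{n-2}c_kV_k+\sum_{2\le q\le n/2}\mu_{W_q}+\operatorname{glob}\Xi .
$$

**(d)** *$\mu\in\operatorname{glob}\mathcal A(M)$ and $V_1\cdot\mu\in\mathcal{LK}(M)+\mathcal V_n$.*

*The data in* (c) *are uniquely determined by $\mu$. Moreover, $V_j\cdot\mu_{W_q}=0$ for all $j\ge1$.*

The angularity of the first sum in (c) is Wannerer's theorem, which we use. That of $\operatorname{glob}\Xi$ is easy. The main new assertions are that every $\mu_{W_q}$ is angular and that the list is complete.

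The coefficients $c_k$ must be constant, whereas the fields $W_q$ need not satisfy any differential equation. For example, for every $h\in C^\infty(\mathbb R^4)$ there is an angular valuation on $\mathbb R^4$ given on polytopes by
$$
\mu(P)=\sum_{\dim F=2}\big(p_{12}^2+p_{34}^2-p_{13}^2-p_{24}^2\big)(\overline F)\ \gamma(F,P)\int_Fh ,
$$
where the $p_{ij}$ are Plücker coordinates. Likewise, if $n\ge4$ and $M$ is not locally conformally flat, the Weyl tensor of $M$ gives a canonical angular valuation outside $\mathcal{LK}(M)+\mathcal V_{n-1}$.

In (b) one may take for $\Gamma$ the Gauss–Bonnet curvature measure, which is isometry invariant. Hence the valuations found in [BFS2] preserve all angular curvature measures, not only the invariant ones.

Theorem A gives the sharp corrected form of the conjecture.

**Corollary B.**

1. *We have $\mathfrak a(M)\subset\mathcal{LK}(M)+\mathcal V_{\lceil n/2\rceil}$. For no $M$ can $\lceil n/2\rceil$ be replaced by a larger integer.*
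2. *A smooth valuation on $M$ is Lipschitz–Killing if and only if it is the restriction to $M\times\{0\}$ of an angular valuation on $M\times\mathbb R^{n+1}$. With $\mathbb R^n$ in place of $\mathbb R^{n+1}$, this is false already for $M=\mathbb R^n$.*

## 2. Preliminaries

Let $E=\mathbb R^n$. Write $\operatorname{Curv}_k$ and $\operatorname{Val}_k$ for the translation-invariant smooth curvature measures and valuations of degree $k$ on $E$; these spaces are zero for $k>n$. Smooth valuations and curvature measures on $E$ are determined by their values on convex polytopes.

We denote by $\Psi^k$ the component of degree $k$ of $\Psi\in\mathcal C(M)$. Then $\Psi$ is angular if and only if every $\Psi^k$ is. Let $\Delta_k$ be the angular curvature measure of pure degree $k$ with weight $1$. On $E$ it is Federer's curvature measure, and it is compatible with restriction to subspaces.

### 2.1. Results used

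**(F1) Filtrations** ([SW, §3.1], building on work of Alesker). Let $\mathcal C_k=\{\Psi:\Psi^j=0\text{ for }j<k\}$. Then $\mathcal V_k=\operatorname{glob}\mathcal C_k$. The *symbol*
$$
\sigma_k(\operatorname{glob}\Psi)_p=\operatorname{glob}\Psi^k_p\qquad(\Psi\in\mathcal C_k)
$$
is well defined on $\mathcal V_k$ and has kernel $\mathcal V_{k+1}$. If $\mu\in\mathcal V_k$ and $\Psi\in\mathcal C_l$, then
$$
\mu\cdot\Psi\in\mathcal C_{k+l},\qquad(\mu\cdot\Psi)^{k+l}_p=\sigma_k(\mu)_p\cdot\Psi^l_p .
$$
Restriction to submanifolds respects products and the filtration. In particular, elements of $\mathcal V_k$ vanish on submanifolds of dimension less than $k$.

**(F2) The product formula** ([AB, Theorem 2], [BFS1, Proposition 2.3 and its proof]). Let $M$ be oriented, and let $\pi\colon SM\to M$ be the sphere bundle, with antipodal map $s$. Suppose that $\mu$ is represented by $(\omega,0)$ and $\Psi$ by $(\psi,0)$, where $\omega,\psi\in\Omega^{n-1}(SM)$. Then $\mu\cdot\Psi$ is represented by the pair
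$$
\Big(\mathrm{GT}(\mathrm{pr}_1^*\psi\wedge\mathrm{pr}_2^*D\omega)+\psi\wedge\pi^*\pi_*\omega,\quad\pi_*(\psi\wedge s^*D\omega)\Big).\tag{1}
$$
Here $D$ is the Rumin differential. The operator $\mathrm{GT}$ is pullback followed by fibre integration in a double fibration $SM\times_MSM\leftarrow\overline{\mathbb P}\to SM$. All we need about this double fibration is that it is constructed naturally, fibre by fibre, from the cotangent spaces of $M$. The action of any valuation on $\mathcal C(M)$ is $C^\infty(M)$-linear, and the product is continuous.

**(F3) Intersection formula** ([Fu]; see [FW, Theorem 2.1]). Let $X\subset E$ be a compact submanifold with corners, and let $m$ be a smooth function on the group of proper rigid motions. Then $\nu(P)=\int\chi(P\cap gX)\,m(g)\,dg$ is a smooth valuation, and
$$
(\nu\cdot\Psi)(P,U)=\int\Psi(P\cap gX,U)\,m(g)\,dg .
$$
The same follows for integrals over affine planes of a fixed dimension, with a smooth weight depending only on their direction. To see this, tile the plane by half-open unit cubes and write a half-open cube as a signed sum of closed faces.

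**(F4) Wannerer's theorems** ([W1, Theorems 1.2 and 1.4]). We have $\mathcal{LK}(M)\subset\mathfrak a(M)$. For $k\le n-2$, the weight of an angular element of $\operatorname{Curv}_k$ is a quadratic form in the Plücker coordinates.

**(F5) Lipschitz–Killing curvature measures** ([BFS1, §2.6], [FW, §3]). We have $V_k=\operatorname{glob}\Lambda_k$ for an angular curvature measure $\Lambda_k$ with components only in degrees $k+2j$, $j\ge0$. Its component of degree $k$ is $\Delta_k$. Its component of degree $k+2j$ at $p$ is a universal $O(n)$-equivariant linear function of $R_p^{\otimes j}$, where $R$ is the curvature tensor.

We also use two classical facts. Klain's theorem [K] states that an even element of $\operatorname{Val}_k$ is determined by its restrictions to $k$-dimensional subspaces, on each of which it is a multiple of the volume. The Minkowski relations [S, §§5.1, 5.4] state that the area measures of a convex body $P$ satisfy $\int v\,dS_j(P,v)=0$ for $0\le j\le n-1$.

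### 2.2. Curvature tensors

The following algebra is standard; compare [L]. Write $\mathcal B_q=\mathcal B_q(E)$ and $\mathcal W_q=\mathcal W_q(E)$.

A bilinear form on $\Lambda^qE$ vanishes on all pairs $(\vec N,\vec N)$ exactly when it is orthogonal to $\mathcal B_q$. Hence every function on $\operatorname{Gr}_q(E)$ that is a quadratic form in the Plücker coordinates equals $N\mapsto B(N)$ for a unique $B\in\mathcal B_q$. Let $\mathbf 1\in\mathcal B_q$ correspond to the constant function $1$. The map $*\otimes*$ is an $O(n)$-equivariant isomorphism $\mathcal B_{n-l}\to\mathcal B_l\subset E^{\otimes2l}$.

The trace $\operatorname{tr}=\sum_i\iota_{e_i}\otimes\iota_{e_i}$ maps $\mathcal B_q$ to $\mathcal B_{q-1}$, and $\mathcal W_q$ is its kernel. The number $(\operatorname{tr}B)(N')$ is the sum of $B(N'\oplus\mathbb Re)$ over the vectors $e$ of any orthonormal basis of $N'^\perp$.

Put $k=n-q$. For $H\in\operatorname{Gr}_{k+1}(E)$, let $\overline B(H)$ be the mean of $B(L^\perp)$ over $L\in\operatorname{Gr}_k(H)$. Then $(\operatorname{tr}B)(H^\perp)=(k+1)\overline B(H)$. Consequently,
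$$
B-c\mathbf 1\in\mathcal W_q\iff\overline B\equiv c.\tag{2}
$$

On $\Lambda^qE\otimes\Lambda^qE$, the anticommutation relations for interior and exterior multiplication give $\operatorname{tr}\operatorname{tr}^*-\operatorname{tr}^*\operatorname{tr}=n-2q$. So $|\operatorname{tr}^*W|^2=(n-2q)|W|^2$ for $W\in\mathcal W_q$, and $\mathcal W_q=0$ if $2q>n$.

If $2q\le n$, put $Z=\bigwedge_{j=1}^q(e_{2j-1}+\sqrt{-1}\,e_{2j})$. Then $Z\otimes Z\in\mathcal B_q\otimes\mathbb C$, because $Z$ is decomposable. It is trace-free, because the factors of $Z$ span an isotropic subspace. Hence $\mathcal W_q\ne0$.

### 2.3. Densities

The *horizontal degree* of a translation-invariant form on $E\times S^{n-1}$ is its degree in the variables of $E$. Let $r\ge1$, and let $\Psi\in\operatorname{Curv}_{n-r}$ be represented by a translation-invariant form $\psi$ of horizontal degree $n-r$. Integration over the normal cycle of a polytope gives
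$$
\Psi(P,U)=\sum_{\dim F=n-r}\operatorname{vol}_{n-r}(F\cap U)\int_{n(P,F)}\rho_\Psi(v,\overline F^\perp)\,dv .
$$
Here $n(P,F)$ is the set of outer unit normals at $F$, and $dv$ is the invariant probability measure on the unit sphere of $\overline F^\perp$.

The *density* $\rho_\Psi(v,N)$ is defined for $N\in\operatorname{Gr}_r(E)$ and unit vectors $v\in N$. If $v,u_2,\dots,u_r$ is an orthonormal basis of $N$ and $\eta=u_2\wedge\dots\wedge u_r$, then
$$
\rho_\Psi(v,N)=C_{n,r}\,\psi_v\big(*(v\wedge\eta)\,;\,\eta\big),\qquad C_{n,r}\ne0.\tag{3}
$$
The first argument of $\psi_v$ is horizontal and the second is tangent to the sphere.

The density and $\Psi$ determine each other, and **$\Psi$ is angular if and only if $\rho_\Psi(v,N)$ does not depend on $v\in N$.** Angular curvature measures are *even*, that is, invariant under $-\mathrm{id}$. In degree $n-1$ the converse holds. In degree $n$ every curvature measure is angular.

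For $B\in\mathcal B_r$, define a form $\omega_B$ by $(\omega_B)_v(*\zeta;\eta)=C_{n,r}^{-1}B(\zeta,v\wedge\eta)$. By (3), its density is $B(N)$. This constructs $\Phi_B$. By (F4), the angular curvature measures on $M$ of pure degree $l\le n-2$ are exactly the $\Phi_A$ with $A$ a smooth section of $\mathcal B_{n-l}(TM)$.

## 3. The shape of the product

To a tensor field $B$ we associate the following tensor fields $S$ and integers $w(S)$.

| $S$ | $B$ | $\nabla B$ | $\nabla^2B$ | $R\otimes B$ | $\nabla R\otimes B$ | $R\otimes\nabla B$ | $R\otimes R\otimes B$ |
|---|---|---|---|---|---|---|---|
| $w(S)$ | 0 | 1 | 2 | 2 | 3 | 3 | 4 |
| indices beyond those of $B$ | 0 | 1 | 2 | 4 | 5 | 5 | 8 |

In each case the number of additional indices is at most $2w(S)$.

**Lemma 1.** *Let $0\le k,l\le n-1$. For each $S$ in the table there is an $O(n)$-equivariant linear map $\Theta_S$ from a tensor power of $E$ to $\operatorname{Curv}_{k+l+w(S)}$, depending only on $n,k,l$, with the following property. For every $M$ and all smooth sections $B$ of $\mathcal B_{n-k}(TM)$ and $A$ of $\mathcal B_{n-l}(TM)$,*
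$$
(\mu_B\cdot\Phi_A)_p=\sum_S\Theta_S(S_p\otimes A_p)\tag{4}
$$
*in every orthonormal frame of $T_pM$.*

*Proof.* The statement is local, so we may orient $M$. Take a positively oriented local orthonormal frame, with coframe $\theta_i$, connection forms $\varphi_{ij}$ and curvature forms $\Omega_{ij}$. Let $v_i$ be the corresponding fibre coordinates on $SM$, and put $\beta_i=dv_i+\sum_j\varphi_{ij}v_j$. To a form $\eta=\sum\eta_{IJ}(x,v)\,\theta_I\wedge\beta_J$ on $SM$, the connection associates the translation-invariant form
$$
\eta_p=\sum\eta_{IJ}(p,v)\,dx_I\wedge dv_J
$$
on $E\times S^{n-1}$. This correspondence is what defines the map $\Psi\mapsto\Psi_p$.

Say that $\eta$ has *type $(j;S)$* if $\eta_p=T(S_p)$ at all points and in all positively oriented orthonormal frames, where $T$ is a universal linear map into the forms of horizontal degree $j$. Thus $\Phi_B$ and $\Phi_A$ are represented by forms $\omega$ and $\psi$ of types $(k;B)$ and $(l;A)$.

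*The exterior derivative.* Extend a given frame at $p$ so that all $\varphi_{ij}$ vanish at $p$. Along the fibre over $p$ we then have
$$
d\theta_i=0,\qquad\beta_i=dv_i,\qquad d\beta_i=\sum_j\Omega_{ij}v_j .
$$
The first derivatives at $p$ of the components of a tensor field are the components of its covariant derivative. Hence, if $\eta$ has type $(j;S)$, then $d\eta$ is a sum of forms of types
$$
(j;S),\qquad(j+1;\nabla S),\qquad(j+2;R\otimes S).\tag{5}
$$
These come from differentiating, respectively, the coefficients in $v$, the coefficients in $x$, and the forms $\beta_i$.

*The Rumin differential.* The contact form is $\alpha=\sum v_i\theta_i$, and $d\alpha=\sum\beta_i\wedge\theta_i$. For an $n$-form $\eta$, there is a unique $(n-2)$-form $\xi$ on $\ker\alpha$ with $d\alpha\wedge\xi=\eta$ on $\ker\alpha$. Put $K\eta=-\alpha\wedge\xi$. By definition,
$$
D\omega=d(\omega+K\,d\omega).
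$$
The operator $K$ is pointwise and universal. It preserves horizontal degree, since $\alpha$ and $d\alpha$ both have horizontal degree $1$. So it preserves types. Applying (5) twice, we see that $D\omega$ is a sum of forms of types $(k+w(S);S)$, with $S$ in the table.

*The product.* The chosen frame trivializes all the bundles in (F2). Each map between them becomes the identity of the base times a fixed map of the fibres. Over $p$, the connection agrees with the product connection. Pullbacks and fibre integrations along these maps therefore act over $p$ by fixed linear operators that preserve horizontal degree.

Wedge products add horizontal degrees. The function $\pi_*\omega$ is zero if $k>0$, and is a universal linear function of $B$ if $k=0$. So (1) gives (4) with universal linear maps $\Theta_S$.

*Equivariance.* Any orthonormal frame at $p$ is positively oriented for some local orientation. Neither $(\mu_B\cdot\Phi_A)_p$ nor the tensors $S_p\otimes A_p$ depend on the orientation. So (4) holds in all orthonormal frames. It therefore remains true when all the $\Theta_S$ are replaced by $g^{-1}\Theta_Sg$, for $g\in O(n)$. Averaging over $g$ makes them equivariant. ∎

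## 4. Trace-free tensors give angular valuations

We will not need to compute the maps $\Theta_S$. As in Weyl's proof of the tube formula and in [FW], we use the first fundamental theorem for the orthogonal group [We]: every invariant linear form on a tensor power is a linear combination of complete contractions.

**Lemma 2.** *Let $q\ge1$ and $s,m\ge0$, and let $\Theta\colon\mathcal W_q\otimes E^{\otimes m}\to\operatorname{Curv}_{n-q+s}$ be linear and $O(n)$-equivariant. If $m\le2s$, then all values of $\Theta$ are angular. If $m<2s$, then $\Theta=0$.*

*Proof.* Put $r=q-s$. If $r<0$, the target is zero. We regard $W\in\mathcal W_q$ as a tensor with two alternating blocks of $q$ slots. Contracting any two of its slots gives zero.

Let $r=0$. The target is $\mathbb R\cdot\operatorname{vol}$, whose elements are angular. The invariant linear form $\Theta$ is a combination of complete contractions. If $m<2s=2q$, each of them contracts two slots of $W$ with each other, so $\Theta=0$.

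Let $r\ge1$, and fix a unit vector $v$. By (3), for each $\Psi\in\operatorname{Curv}_{n-r}$ there is a unique $b_\Psi\in\mathcal B_{r-1}(v^\perp)$ such that $\rho_\Psi(v,\mathbb Rv\oplus N')=b_\Psi(N')$ for all $N'\in\operatorname{Gr}_{r-1}(v^\perp)$. For $u_i,u_i'\in v^\perp$, the expression
$$
b_{\Theta(W\otimes x_1\otimes\dots\otimes x_m)}(u_2\wedge\dots\wedge u_r,\ u_2'\wedge\dots\wedge u_r')\tag{6}
$$
is multilinear and invariant under the stabilizer $O(v^\perp)$ of $v$.

Extend (6) to a full tensor power of $E$, using the orthogonal projections onto $\mathcal W_q$ and $v^\perp$. Apply the first fundamental theorem for $O(v^\perp)$, noting that $E=\mathbb Rv\oplus v^\perp$ and that the inner product of $v^\perp$ is $\langle\cdot,\cdot\rangle-\langle\cdot,v\rangle\langle\cdot,v\rangle$. It follows that (6) is a linear combination of terms in which some slots are contracted with $v$ and the others are contracted in pairs.

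Now take $u_i'=u_i$, where $v,u_2,\dots,u_r$ is an orthonormal basis of a subspace $N$. Then (6) is the density of $\Theta(W\otimes x_1\otimes\dots\otimes x_m)$ at $(v,N)$.

Consider a term that does not vanish identically. No two slots of $W$ are contracted with each other, and each block of $W$ receives $v$ at most once. So at least $2q-2$ slots of $W$ receive distinct entries of the list
$$
x_1,\dots,x_m,\ u_2,u_2,\ \dots,\ u_r,u_r .
$$
This list has $m+2r-2\le2s+2r-2=2q-2$ entries. If $m<2s$, there is no such term, so $\Theta=0$.

If $m=2s$, every entry of the list is inserted into $W$, and each block receives $v$ exactly once. The two copies of $u_i$ go into different blocks. The term is therefore
$$
\pm W(\vec N\wedge x_I,\ \vec N\wedge x_J),\qquad\vec N=v\wedge u_2\wedge\dots\wedge u_r,
$$
where $I\sqcup J=\{1,\dots,2s\}$, $|I|=|J|=s$ and $x_I=\bigwedge_{i\in I}x_i$. Thus there are constants $c_I$ such that
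$$
\rho_{\Theta(W\otimes x_1\otimes\dots\otimes x_m)}(v,N)=\sum_Ic_I\,W(\vec N\wedge x_I,\ \vec N\wedge x_J)
$$
for our fixed $v$ and all $W$, $x_i$ and $N\ni v$.

Both sides are $O(n)$-invariant functions of $(W,x_1,\dots,x_m,v,N)$. So the identity holds for all $v$, with the same constants. Its right side does not depend on $v$, which proves angularity. ∎

**Proposition 3.** *Let $2\le q\le n/2$, and let $W$ be a smooth section of $\mathcal W_q(TM)$. Then $\mu_W$ is angular, and $V_j\cdot\mu_W=0$ for $j\ge1$.*

*Proof.* Let $\Psi$ be angular of pure degree $l$. Since $\mu_W\in\mathcal V_{n-q}\subset\mathcal V_2$, we have $\mu_W\cdot\Psi=0$ if $l\ge n-1$. Otherwise $\Psi=\Phi_A$, and we regard $A_p$ as an element of $\mathcal B_l\subset E^{\otimes2l}$.

Apply Lemma 1 with $B=W$. The subbundle $\mathcal W_q(TM)$ is parallel. So, after reordering the factors, $S_p\otimes A_p$ lies in $\mathcal W_q\otimes E^{\otimes m}$ with
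$$
m\le2w(S)+2l .
$$
The corresponding term of (4) has degree $n-q+s$, where $s=w(S)+l$. An equivariant map on a subrepresentation extends by zero on its orthogonal complement, so Lemma 2 applies. Each term of (4) is therefore angular, and so is $\mu_W\cdot\Psi$.

Now let $\Psi$ be the component of $\Lambda_1$ of degree $l=1+2j\le n-2$. By (F5), $A_p$ is an equivariant linear function of $R_p^{\otimes j}\in E^{\otimes(2l-2)}$. We may then take $m\le2w(S)+2l-2<2s$, and every term vanishes by Lemma 2. Hence $\mu_W\cdot\Lambda_1=0$. Globalizing gives $V_1\cdot\mu_W=0$, and the claim for all $V_j$ with $j\ge1$ follows. ∎

## 5. Two obstructions

### 5.1. The symbol

**Proposition 4.** *Let $0\le k\le n-2$ and $\nu\in\operatorname{Val}_k$. Suppose that $\nu\cdot\Delta_0$ is angular, say $\nu\cdot\Delta_0=\Phi_B$. Then $\nu=\mu_B$ and $B\in\mathbb R\mathbf 1\oplus\mathcal W_{n-k}$.*

*Proof.* Globalizing gives $\nu=\nu\cdot\chi=\mu_B$. The case $k=0$ is trivial, so let $k\ge1$. By (2), we must show that $\overline B$ is constant on $\operatorname{Gr}_{k+1}(E)$.

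*Step 1: reduction to $n=k+2$.* Any two $(k+1)$-dimensional subspaces are joined by a chain in which consecutive members lie in a common $(k+2)$-dimensional subspace. Restriction to a subspace respects products. It also preserves angularity and weights, because external angles do not depend on the ambient space. So we may assume that $n=k+2\ge3$. Then $\operatorname{tr}B$ is a symmetric $2$-tensor, and we must show that its trace-free part is zero.

*Step 2: reduction to one family of valuations.* Let $X$ be the space of all $\nu\in\operatorname{Val}_k$ for which $\nu\cdot\Delta_0$ is angular. By the first line of the proof, $X$ is a finite-dimensional $O(n)$-module of even valuations. Sending $\nu$ to the trace-free part of $\operatorname{tr}B$ is an equivariant map from $X$ to the irreducible module $S^2_0$ of trace-free symmetric matrices. Suppose this map is nonzero. Then there is an equivariant injection $S_0^2\to X$.

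Fix $L_0\in\operatorname{Gr}_k(E)$. By Klain's theorem, an equivariant linear map from $S_0^2$ to the even part of $\operatorname{Val}_k$ is determined by its composition with restriction to $L_0$. This composition is an $O(k)\times O(2)$-invariant linear form on $S_0^2$. Such forms make up a one-dimensional space. So any two such equivariant maps are proportional.

One such map is $Q\mapsto\nu_Q$, where
$$
\nu_Q(P)=\int_{\operatorname{Gr}_2(E)}\operatorname{tr}(Q\pi_H)\int_{H^\perp}\chi\big(P\cap(H+y)\big)\,dy\,dH .
$$
Here $\pi_H$ is the orthogonal projection onto $H$, and $dH$ is the invariant probability measure. Hence $\nu_Q\in X$ for every $Q\in S^2_0$. We show that this is false.

*Step 3: the density of $\nu_Q\cdot\Delta_0$.* Let $F$ be a $k$-face of a full-dimensional parallelotope $P$, with normal plane $N$, and let $U\subset\operatorname{relint}F$. Let $J(H)$ be the absolute value of the determinant of $\pi_H\colon N\to H$. It is nonzero for almost every $H$.

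The set of $y\in H^\perp$ for which $H+y$ meets $U$ has measure $J(H)\operatorname{vol}_k(U)$. For such $y$, the intersection point is a vertex of the polygon $P\cap(H+y)$. Its normal cone in $H$ is the projection of the normal cone of $P$ at $F$. The map $v\mapsto\pi_Hv/|\pi_Hv|$ between the unit circles of $N$ and $H$ has Jacobian $J(H)/|\pi_Hv|^2$. By (F3), the density of $\nu_Q\cdot\Delta_0$ is therefore
$$
\rho(v,N)=\int_{\operatorname{Gr}_2(E)}\frac{J(H)^2}{|\pi_Hv|^2}\operatorname{tr}(Q\pi_H)\,dH .
$$

Let $v,w$ be an orthonormal basis of $N$, and take $Q=v\otimes v-w\otimes w$. A random plane $H$ has an orthonormal basis
$$
a,\qquad\cos\vartheta\,v+\sin\vartheta\,a',
$$
where $(a,a')$ is a uniformly distributed orthonormal pair in $v^\perp$, independent of $\vartheta$. Writing $\mathbb E$ for expectation, we have $\mathbb E\cos^2\vartheta=\mathbb E|\pi_Hv|^2=2/n$.

Put $x=\langle a,w\rangle$ and $x'=\langle a',w\rangle$. Then
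$$
\frac{J(H)^2}{|\pi_Hv|^2}=x^2,\qquad\operatorname{tr}(Q\pi_H)=\cos^2\vartheta-x^2-x'^2\sin^2\vartheta .
$$
The pair $(x,x')$ is distributed as two coordinates of a uniform point of $S^{n-2}$. Hence
$$
\mathbb Ex^2=\frac1{n-1},\qquad\mathbb Ex^4=\frac3{n^2-1},\qquad\mathbb Ex^2x'^2=\frac1{n^2-1}.
$$
It follows that
$$
\rho(v,N)=\frac2{n(n-1)}-\frac3{n^2-1}-\frac{n-2}{n(n^2-1)}=-\frac{2(n-2)}{n(n^2-1)}\ne0 .
$$
The reflection exchanging $v$ and $w$ preserves $N$ and sends $Q$ to $-Q$. So $\rho(w,N)=-\rho(v,N)\ne\rho(v,N)$. Thus $\nu_Q\cdot\Delta_0$ is not angular, a contradiction. ∎

### 5.2. The scalar part of the symbol is constant

**Proposition 5.** *Let $0\le k\le n-2$, $c\in C^\infty(M)$ and $\Psi\in\mathcal C_{k+1}$. Put $\mu=\operatorname{glob}(c\Delta_k+\Psi)$. Let $\Gamma$ be angular with $\Gamma^0=\Delta_0$. If $(\mu\cdot\Gamma)^{k+1}$ is angular, then $c$ is constant.*

*Proof.* Apply Lemma 1 with $B=c\mathbf 1$ and $\Phi_A=\Delta_0$. Together with (F1), it gives
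$$
(\mu\cdot\Gamma)^{k+1}_p=\Theta(\nabla c(p))+c(p)\,V_k\cdot\Gamma^1_p+(\operatorname{glob}\Psi^{k+1}_p)\cdot\Delta_0,\tag{7}
$$
where $\Theta\colon E\to\operatorname{Curv}_{k+1}$ is an equivariant linear map depending only on $n$ and $k$.

*Step 1: $\Theta(\nabla c(p))=0$.* Let $\Pi=n\int_{O(n)}\operatorname{tr}(g)\,g\,dg$ be the projection of $\operatorname{Curv}_{k+1}$ onto the isotypic component of the standard representation $E$. It fixes the values of $\Theta$. It annihilates even elements, in particular the left side of (7) and $V_k\cdot\Gamma_p^1$.

Consider any equivariant linear map $a\mapsto\Upsilon_a$ from $E$ to $\operatorname{Curv}_{k+1}$. The density of $\Upsilon_a$ has the form $\langle a,y(v,N)\rangle$ with $y$ equivariant. The orthogonal map that fixes $v$ and equals $-1$ on $v^\perp$ preserves $(v,N)$. So $y(v,N)$ is a multiple of $v$. The factor is constant, because $O(n)$ acts transitively on the pairs $(v,N)$. For polytopes $P$ we get
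$$
(\operatorname{glob}\Upsilon_a)(P)=\text{const}\cdot\int\langle a,v\rangle\,dS_{k+1}(P,v)=0
$$
by the Minkowski relations. Hence $\operatorname{glob}\circ\,\Pi=0$.

The map $\Upsilon\mapsto(\operatorname{glob}\Upsilon)\cdot\Delta_0$ is continuous and equivariant, so it commutes with $\Pi$. Therefore $\Pi$ also annihilates the last term of (7). Applying $\Pi$ to (7) gives $\Theta(\nabla c(p))=0$.

*Step 2: $\Theta$ is injective.* Suppose that $\Theta(a)=0$ for a unit vector $a$. On $E$, define the smooth valuations
$$
m_j(P)=\int\langle a,x\rangle\,\Delta_j(P,dx).
$$
Apply Lemma 1 on $E$, with $B=\langle a,x\rangle\mathbf 1$ and $\Phi_A=\Delta_0$. Here $R=0$ and $\nabla^2B=0$, so
$$
m_k\cdot\Delta_0=\langle a,x\rangle\,(V_k\cdot\Delta_0)+\Theta(a).
$$
Our assumption therefore implies
$$
(m_k\cdot\Delta_0)(P,U)=0\qquad\text{whenever }U\subset a^\perp.\tag{8}
$$
Statement (8) passes to any $(k+2)$-dimensional subspace containing $a$. So it suffices to refute it when $n=k+2$.

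Let $\mathbb B(x,r)$ be the closed ball with centre $x$ and radius $r$, and put
$$
\nu_r(P)=\int_E\chi(P\cap\mathbb B(x,r))\,\langle a,x\rangle\,dx .
$$
For convex $P$, this is the integral of $\langle a,x\rangle$ over the parallel body of $P$. The local Steiner formula and the Minkowski relations give the classical expansion [S, §5.4]
$$
\nu_r=\sum_{j=0}^n\kappa_{n-j}\,r^{n-j}\,m_j,\tag{9}
$$
where $\kappa_i$ is the volume of the unit ball in $\mathbb R^i$.

Let $P$ be a large cube with a facet in $a^\perp$ whose outer normal is $a$. Let $U$ be a subset of this facet with $\operatorname{vol}_{n-1}(U)=1$, at distance more than $2$ from the other facets. For $|t|<1$, put
$$
G(t)=\Delta_0\big(\mathbb B(ta,1)\cap\{\langle a,\cdot\rangle\le0\},\ a^\perp\big).
$$
The measure $\Delta_0$ of a convex body has total mass $1$. Subtracting the mass of the spherical part of the boundary shows that $G(t)$ is the normalized measure of $\{u\in S^{n-1}:\langle a,u\rangle\ge-t\}$. So $G$ is strictly increasing.

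Let $0<r<1$. In (F3), write the centre of the ball as $x=y+rta$ with $y\in a^\perp$, and integrate first over $y$. This gives
$$
(\nu_r\cdot\Delta_0)(P,U)=r^2\int_{-1}^1t\,G(t)\,dt>0 .
$$
Comparing coefficients of $r^2$ by means of (9), we find $(m_{n-2}\cdot\Delta_0)(P,U)>0$. This contradicts (8).

Steps 1 and 2 give $\nabla c=0$. Since $M$ is connected, $c$ is constant. ∎

## 6. Proofs of the main results

### Proof of Theorem A

**(c) ⇒ (a).** The $V_k$ are angular by (F4), and the $\mu_{W_q}$ are angular by Proposition 3. Let $\Psi$ be angular. By (F1), $(\operatorname{glob}\Xi)\cdot\Psi$ lies in $\mathcal C_{n-1}$, and its component of degree $n-1$ at $p$ is $(\operatorname{glob}\Xi_p^{n-1})\cdot\Psi_p^0$. Both factors are even, so this component is even, hence angular. The component of degree $n$ is automatically angular.

**(a) ⇒ (b).** Take $\Gamma=\Delta_0$.

**(b) ⇒ (c).** After dividing $\Gamma$ by a nowhere vanishing function, we may assume that $\Gamma^0=\Delta_0$. We show by descending induction on $k$ that every $\mu\in\mathcal V_k$ with $\mu\cdot\Gamma$ angular has the form (c). This is clear for $k=n$.

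Let $k<n$, and put $\Phi=(\mu\cdot\Gamma)^k$. This curvature measure is angular, and $\Phi_p=\sigma_k(\mu)_p\cdot\Delta_0$ by (F1). Globalizing gives $\operatorname{glob}\Phi_p=\sigma_k(\mu)_p$, so
$$
\mu-\operatorname{glob}\Phi\in\mathcal V_{k+1}.\tag{10}
$$
If $k=n-1$, then (10) already shows that $\mu$ has the form (c).

Let $k\le n-2$. By Proposition 4, $\Phi=c\Delta_k+\Phi_W$ for a function $c$ and a section $W$ of $\mathcal W_{n-k}(TM)$. Both are smooth, because they are obtained from $\Phi$ by linear projections. If $n-k>n/2$, then $W=0$. Otherwise Proposition 3 applies. In either case $\mu_W$ is angular, so $(\mu-\mu_W)\cdot\Gamma$ is angular.

By (10), $\mu-\mu_W=\operatorname{glob}(c\Delta_k+\Psi)$ with $\Psi\in\mathcal C_{k+1}$. Proposition 5 shows that $c$ is constant. Then
$$
\mu'=\mu-\mu_W-cV_k
$$
lies in $\mathcal V_{k+1}$ by (F5), and $\mu'\cdot\Gamma$ is angular by (F4). The induction hypothesis applies to $\mu'$.

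**(c) ⇒ (d).** By (F5), $\mu\in\operatorname{glob}\mathcal A(M)$. We have $V_1\cdot\mu_{W_q}=0$ by Proposition 3, and $V_1\cdot\operatorname{glob}\Xi\in\mathcal V_n$ by (F1).

**(d) ⇒ (c).** Write $\mu=\operatorname{glob}\Phi$ with $\Phi\in\mathcal A(M)\cap\mathcal C_k$. We use descending induction on $k$. There is nothing to prove for $k\ge n-1$.

Let $k\le n-2$ and $\Phi^k=\Phi_B$. The valuation $V_1\cdot\mu$ lies in $\mathcal V_{k+1}\cap(\mathcal{LK}(M)+\mathcal V_n)$, and $k+1<n$. So its symbol $V_1\cdot\mu_{B_p}$ is a multiple of $V_{k+1}$, with a factor independent of $p$.

On the other hand, let $H\in\operatorname{Gr}_{k+1}(T_pM)$, and apply Crofton's formula for $V_1$ and (F3) inside $H$. This shows that the restriction of $V_1\cdot\mu_{B_p}$ to $H$ is $C_k\,\overline{B_p}(H)\operatorname{vol}_H$, where $C_k>0$ depends only on $k$. Hence $\overline{B_p}(H)$ is a constant $c$, independent of $p$ and $H$.

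By (2), $B=c\mathbf 1+W$ with $W$ trace-free. Now $\Phi-c\Lambda_k-\Phi_W$ lies in $\mathcal A(M)\cap\mathcal C_{k+1}$, and its globalization satisfies (d). The induction hypothesis applies to it.

**Uniqueness.** Suppose that a sum as in (c) is zero, and that its data vanish in all degrees below $k$. Evaluate its symbol $\sigma_k$ on a unit cube in $L\in\operatorname{Gr}_k(T_pM)$.

For $k\le n-2$ this gives $c_k+W_{n-k}(L^\perp)=0$ for all $L$, where absent terms are read as zero. By (2), $c_k=0$, and then $W_{n-k}=0$. For $k\ge n-1$ it shows that the weight of $\Xi^k$ is zero. So all the data vanish.

The last assertion of the theorem is part of Proposition 3. ∎

### Proof of Corollary B

(1) The valuations $\mu_{W_q}$ and $\operatorname{glob}\Xi$ in (c) lie in $\mathcal V_{\lceil n/2\rceil}$. For sharpness, we need an angular valuation in $\mathcal V_{\lceil n/2\rceil}$ whose symbol is not a constant multiple of $V_{\lceil n/2\rceil}$. If $n\ge4$, take $\mu_W$ with $W$ a nonzero section of $\mathcal W_{\lfloor n/2\rfloor}(TM)$. If $n=2$ or $3$, take $\operatorname{glob}(h\Delta_{n-1})$ with $h$ nonconstant.

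(2) The intrinsic volumes of $M\times\mathbb R^{n+1}$ are angular and restrict to those of $M$. Conversely, by (1), an angular valuation on $M\times\mathbb R^{n+1}$ is Lipschitz–Killing modulo $\mathcal V_{n+1}(M\times\mathbb R^{n+1})$. That space restricts to zero on $M$.

For the last claim, let $M=\mathbb R^n\subset\mathbb R^{2n}$. Since $\mathcal W_n(\mathbb R^{2n})$ is nonzero and invariant under rotations, it contains a tensor $W$ with $W(M^\perp)=1$. For every smooth function $h$, the angular valuation $\mu_{hW}$ restricts to the measure $h\operatorname{vol}_M$. This is not Lipschitz–Killing unless $h|_M$ is constant. ∎

## 7. The other convention in degree $n-1$

Some authors regard every curvature measure of degree $n-1$ as angular, whether or not it is even; see [FW, §2.1]. Call $\Psi$ *weakly angular* if $\Psi^k$ is angular for all $k\le n-2$. With this convention the answer changes only in degrees $n-2$ and $n-1$.

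**Theorem A′.** *The valuations that preserve weakly angular curvature measures form the space*
$$
\mathfrak a(M)+\{\operatorname{glob}(c\Delta_{n-2}):c\in C^\infty(M)\}+\mathcal V_{n-1}.
$$

*Proof.* The weakly angular curvature measures form the space $\mathcal A(M)+\mathcal C_{n-1}$. The first and third summands preserve it by (F1). So does the second, by (F1) and the angularity of $V_{n-2}\cdot\Delta_0$ on $E$.

Conversely, run the proof of (b) ⇒ (c) with $\Gamma=\Delta_0$. For $k\le n-3$ it uses only the components of degrees $k$ and $k+1\le n-2$, so it is unchanged. For $k=n-2$, Proposition 4 and (10) give $\mu\in\operatorname{glob}(c\Delta_{n-2})+\mu_W+\mathcal V_{n-1}$. ∎

The inclusion in (F4) is stated in [W1] for the convention of Section 1, while the last step of its proof treats all curvature measures of degree $n-1$ as angular. This causes no difficulty, because the weak form of the inclusion implies the form we use.

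Indeed, let $\Psi$ be angular on $M$ of pure degree $l$. If $l\ge n-1$, then $V_1\cdot\Psi\in\mathcal C_n$ is angular. Otherwise, extend $\Psi$ to an angular curvature measure $\widetilde\Psi$ on $M\times\mathbb R$ by pulling back the quadratic form on $\Lambda^lTM$ that gives its weight. By the weak form of the inclusion, $V_1\cdot\widetilde\Psi$ is angular in all degrees up to $n-1$.

Since $M\times\mathbb R$ carries the product connection, restriction to $M\times\{0\}$ commutes with $\Psi\mapsto\Psi_p$. It therefore preserves degrees and weights. Hence $V_1\cdot\Psi$ is angular in all degrees.

## References

**[AB]** S. Alesker, A. Bernig, *The product on smooth and generalized valuations*, Amer. J. Math. 134 (2012), 507–560.

**[BFS1]** A. Bernig, J. H. G. Fu, G. Solanes, *Integral geometry of complex space forms*, Geom. Funct. Anal. 24 (2014), 403–492.

**[BFS2]** A. Bernig, J. H. G. Fu, G. Solanes, *Dual curvature measures in Hermitian integral geometry*, in: Analytic Aspects of Convexity, Springer INdAM Ser. 25, 2018, 1–17.

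**[Fu]** J. H. G. Fu, *Intersection theory and the Alesker product*, Indiana Univ. Math. J. 65 (2016), 1347–1371.

**[FW]** J. H. G. Fu, T. Wannerer, *Riemannian curvature measures*, Geom. Funct. Anal. 29 (2019); arXiv:1711.02155.

**[K]** D. A. Klain, *Even valuations on convex bodies*, Trans. Amer. Math. Soc. 352 (2000), 71–93.

**[L]** M.-L. Labbi, *Double forms, curvature structures and the $(p,q)$-curvatures*, Trans. Amer. Math. Soc. 357 (2005); arXiv:math/0404081.

**[S]** R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

**[SW]** G. Solanes, T. Wannerer, *Integral geometry of exceptional spheres*, J. Differential Geom. 117 (2021); arXiv:1708.05861.

**[W1]** T. Wannerer, *Classification of angular curvature measures and a proof of the angularity conjecture*, arXiv:1808.03048.

**[W2]** T. Wannerer, *On the extendability by continuity of angular valuations on polytopes*, J. Funct. Anal. 279 (2020); arXiv:1907.11606.

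**[We]** H. Weyl, *The Classical Groups*, Princeton University Press, 1939.
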